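# On the range of the smoothing theory delooping of disc diffeomorphism and embedding spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\neq4$, Salvatore and Turchin delooped three spaces of smooth embeddings $D^m\hookrightarrow D^n$ in terms of topological Stiefel manifolds. We settle the remaining dimension: their comparison maps are equivalences if and only if $n\ne4$ or $m=1$. In particular, the Morlet map $\mathrm{Diff}_\partial(D^4)\to\Omega^5(\mathrm{TOP}_4/\mathrm O_4)$ is not an equivalence, even rationally on identity components, and $\mathrm{TOP}_4/\mathrm{PL}_4$ is not a $K(\mathbb Z/2,3)$. We construct a topological $\mathbb R^4$-bundle over $S^8$ with $p_2\neq0$, and use $SU(3)$ instantons to show that no such bundle comes from diffeomorphisms of the disc.

## 1. Introduction

Smoothing theory identifies $\mathrm{Diff}_\partial(D^n)$ with $\Omega^{n+1}(\mathrm{PL}_n/\mathrm O_n)$ for all $n$, and with $\Omega^{n+1}(\mathrm{TOP}_n/\mathrm O_n)$ for $n\ne4$ [BL, KS]. Salvatore and Turchin [ST], building on work of Lashof and Sakai, extended this to embeddings, framed embeddings, and embeddings modulo immersions. Put $\mathrm V_{n,m}=\mathrm O_n/\mathrm O_{n-m}$ and $\mathrm V^t_{n,m}=\mathrm{TOP}_n/\mathrm{TOP}_{n,m}$. For all $1\le m\le n$ their constructions give *comparison maps*

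$$
\begin{aligned}
\gamma&:\mathrm{Emb}_\partial(D^m,D^n)^\times\to\Omega^m\mathrm{hofiber}(\mathrm V_{n,m}\to \mathrm V^t_{n,m}),\\
\gamma^{fr}&:\mathrm{Emb}^{fr}_\partial(D^m,D^n)^\times\to\Omega^{m+1}(\mathrm V^t_{n,m}/\!\!/\mathrm O_n),\\
\bar\gamma&:\overline{\mathrm{Emb}}_\partial(D^m,D^n)^\times\to\Omega^{m+1}\mathrm V^t_{n,m}.
\end{aligned}
$$

Here $\times$ selects the invertible components. The first is a map of $E_m$-algebras, and the other two are maps of $E_{m+1}$-algebras. For $m=n$, the map $\gamma$ is the Morlet map. The main theorem of [ST] says that all three are equivalences if $n\neq4$. We find the exact range.

**Theorem A.** *Each comparison map is an equivalence if and only if $n\ne4$ or $m=1$. For $n=4$ and $m=2,3,4$, each of them fails to be surjective on $\pi_{6-m}\otimes\mathbb Q$.*

The new content is the failure. The additional positive case $(n,m)=(4,1)$ follows quickly from the PL result of [ST] and a theorem of Kurata, a combination that Cha and Kim [CK] have already used in low degrees.

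The failure comes from two results on rational Pontryagin classes. For $\xi\in\pi_{4k-1}\mathrm{TOP}_4$, let $p_k(\xi)$ be the Pontryagin number of the associated $\mathbb R^4$-bundle over $S^{4k}$.

**Theorem B.** *One has $p_2\ne e^2$ in $H^8(B\mathrm{STOP}_4;\mathbb Q)$. Moreover, there is $\xi\in\pi_7\mathrm{TOP}_4$ with $p_2(\xi)\ne0$.*

Weiss [Wei] discovered that Euclidean bundles of large rank violate the vanishing relations for Pontryagin classes. Krannich and Kupers [KK] realized every $p_k$ over a sphere in every rank at least six. In rank four, Galatius and Randal-Williams [GR] proved $p_2\neq e^2$ in $H^8(-;\mathbb Z)\otimes\mathbb Q$. They left open whether the difference is nonzero on any closed 8-manifold.

Write $\overline{\mathrm{Diff}}_\partial(D^4)=\overline{\mathrm{Emb}}_\partial(D^4,D^4)$.

**Theorem C.** *Let $k\ge2$. If $\xi$ lies in the image of $\bar\gamma:\pi_{4k-6}\overline{\mathrm{Diff}}_\partial(D^4)\to\pi_{4k-1}\mathrm{TOP}_4$, then $p_k(\xi)=0$.*

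**Corollary 1.1.** *The class $p_k$ vanishes on $\pi_{4k}B\mathrm{PL}_4$ for all $k\geq2$, and $p_2=e^2$ in $H^8(B\mathrm{SPL}_4;\mathbb Q)$. Furthermore, $\pi_7(\mathrm{TOP}_4/\mathrm{PL}_4)\otimes\mathbb Q\neq0$.*

In every other dimension, $\mathrm{TOP}_n/\mathrm{PL}_n$ is a point or a $K(\mathbb Z/2,3)$ [KS]. Gauge theory is known to obstruct smoothing theory for many 4-manifolds, see the survey [Ko]. For the disc, Lin and Xie [LX] showed that Watanabe's classes survive under the Morlet map. The recent preprint [KPT] announces exotic diffeomorphisms of $S^4$. Our obstruction is independent of it and lives in the higher rational homotopy groups.

Theorem A concerns the comparison maps, and does not exclude an unrelated abstract equivalence of the spaces. We also do not address whether the PL deloopings for $n=4$, $m\geq2$ respect the little discs actions.

### 1.1. Organization of the paper and origin of the methods

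Section 2 fixes notation. Section 3 proves Theorem B. As in [GR], we localize at the cone point over a homology sphere with a group action, but our group is the circle.

Section 4 obtains relations on a family of $SU(2)$ instanton moduli spaces by viewing it as the reducible locus of an $SU(3)$ moduli space. Such cobordism arguments go back to Donaldson and to Pidstrigach–Tyurin; compare Baraglia's constraints on the Dirac index [Ba]. We borrow the blow-up of reducibles from [KM] and an $L^p$ estimate from [DS].

Section 5 studies the contribution of concentrated instantons to the index formula, using eta forms and a rotation argument in the spirit of [Bu]. Section 6 identifies this contribution with $p_k(\xi)$ and proves Theorem C. Section 7 proves Theorem A and the corollary.

## 2. Conventions and prerequisites

Cohomology has rational coefficients, or real ones when forms are used. Equivalence means weak equivalence. The signature theorem holds for closed oriented topological manifolds [KS].

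### 2.1. The comparison maps

We use the simplicial models of [ST]. Let $H_m\cong D^m\times D^{n-m}$ be a tubular neighborhood of $D^m$ in $D^n$. Let $\overline{\mathrm{Emb}}_m$ be the space of smooth embeddings $H_m\to D^n$, standard near $\partial D^m\times D^{n-m}$, together with a relative null-homotopy of the derivative $H_m\to \mathrm{GL}_n$. It is equivalent to $\overline{\mathrm{Emb}}_\partial(D^m,D^n)$. Define $\mathrm t\overline{\mathrm{Emb}}_m$ in the same way, using topological embeddings and $\mathrm{TOP}_n$.

The components of $\mathrm t\overline{\mathrm{Emb}}_m$ with unknotted core form a space equivalent to $\Omega^{m+1}\mathrm V^t_{n,m}$, and $\bar\gamma$ is the forgetful map. The fiber over the standard embedding gives a map

$$j_m:\Omega^{m+1}\mathrm{TOP}_n\to \mathrm t\overline{\mathrm{Emb}}_m ,$$

which is an equivalence for $m=n$ by the Alexander trick.

All this, and the analogous definitions of $\gamma$ and $\gamma^{fr}$, is contained in the zigzags of [ST, §11]. There $n\ne4$ is used only to show that the forgetful maps are equivalences. For $n=4$, invertible knots are topologically trivial [ST, §2.4], so the maps are still defined. They give maps of fiber sequences out of

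$$\overline{\mathrm{Emb}}_\partial\to \mathrm{Emb}_\partial\to\Omega^m\mathrm V_{n,m},\qquad \overline{\mathrm{Emb}}_\partial\to \mathrm{Emb}^{fr}_\partial\to\Omega^m\mathrm O_n,\tag{2.1}$$

which are the identity on the bases.

### 2.2. Instantons

For a unitary connection $A$ on a bundle $P$ over an oriented Riemannian 4-manifold, put

$$\mathcal D_A=d_A^*\oplus\sqrt2\,d_A^+:\Omega^1(P)\to\Omega^0(P)\oplus\Omega^+(P).$$

This is a Dirac operator with index density $I\cdot\mathrm{ch}(P)$, where

$$I=-\tfrac12(\mathcal L+e),\qquad \mathcal L=\prod_{i=1}^2\frac{x_i}{\tanh(x_i/2)}=\sum_{j\ge0}4^{1-j}L_j .$$

If $A$ is anti-self-dual, then $\mathcal D_A$ is invertible exactly when the complex $\Omega^0(P)\to\Omega^1(P)\to\Omega^+(P)$ is acyclic. This condition is conformally invariant.

An *instanton* will be an anti-self-dual connection with $c_2=1$ on a 4-sphere. For $SU(2)$ we always couple $\mathcal D_A$ to the rank two bundle, so its index is zero.

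Let $A_0$ be the Levi-Civita connection on the spinor bundle $S^-$ of the round sphere $\mathbb R^4\cup\infty$. By the Weitzenböck formula, $\mathcal D_{A_0}$ is onto, hence invertible. On the round sphere, every $SU(2)$ instanton is obtained from $A_0$ by a translation and a dilation, and every $SU(3)$ instanton is the sum of one of these and a trivial line bundle [AHS, §§8–9].

We write $\omega$ for the round volume form of $S^4$ with integral one.

## 3. Proof of Theorem B

We use three facts about compact simply connected oriented topological 4-manifolds.

1. Every homology 3-sphere bounds a contractible one, and a contractible one with boundary $S^3$ is a disc [Fr].
2. Those bounded by a given homology sphere are classified by the intersection form and the Kirby–Siebenmann invariant [Fr, Bo].
3. If $\Delta$ is contractible, then $\mathrm{Homeo}_\partial(\Delta)$ is connected [OP, Theorem A]. This builds on work of Perron and Quinn.

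**Proposition 3.1.** *There is an oriented topological bundle $Q\to\mathbb{CP}^2$ with closed 4-dimensional fibers whose vertical tangent bundle satisfies $\langle e^2,[Q]\rangle=31$ and $\langle p_2,[Q]\rangle=985/7$.*

*Proof.* **The fiber.** Let $S^1$ act on $D^4\subset\mathbb C^2$ with weights $(2,3)$. Form $W$ by attaching a 2-handle with framing $+1$ along a free orbit in $S^3$. Nearby orbits have linking number $6$, so in the coordinates of the attaching region the action has weights $(1,5)$. It extends linearly over the handle, whose orientation is opposite to the complex one. Thus $W$ has two fixed points $q_1,q_2$, with oriented weights $(2,3)$ and $(1,-5)$. Its intersection form is $\langle1\rangle$.

Cap off the homology sphere $\partial W$ by a contractible manifold $\Delta$, and put $M=W\cup\Delta$. By (2), $W\cong M\#(-\Delta)$. Hence $W=W_0\cup_{S^3}K$, where $K$ is a punctured copy of $-\Delta$ containing $\partial W$. By (1), $D=K\cup\Delta$ is a disc. The inclusion $W_0\subset W$ is a homology equivalence.

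**The bundle.** Write $\mathbb{CP}^2=B_1\cup B_2$, where $B_1$ is a tubular neighborhood of a line and $B_2$ is a ball. Let $\mathcal W=S^5\times_{S^1}W$, trivialized over $B_2$. By (3), the loop in $\mathrm{Homeo}(\partial W)$ given by the action lifts to a loop in $\mathrm{Homeo}(\Delta)$. So over $B_1\simeq S^2$ we can cap off $\mathcal W$ by a $\Delta$-bundle.

Over $\partial B_2$, the resulting $M$-bundle is the union of $\partial B_2\times W_0$ and a $D$-bundle trivialized near its boundary. The Alexander trick extends this trivialization over the $D$-bundle. We can therefore glue in $B_2\times M$, obtaining $Q$.

**Its characteristic numbers.** Put $\widehat W=W/\partial W$, with third fixed point $q_3$. There is a fiber homotopy equivalence $Q\to S^5\times_{S^1}\widehat W$. Over $B_1$ it collapses the $\Delta$-bundle. On $B_2\times W_0$ it is the inclusion. It extends over $B_2\times D$ because $D/\Delta$ is contractible. Hence $H^4(Q)=H^4_{S^1}(\widehat W)$.

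Let $u$ be the standard generator of $H^2(BS^1)$. By the localization theorem, equivariant integration over $\widehat W$ is a linear combination of the restrictions to the fixed points. The Thom classes at $q_1,q_2$ determine two coefficients, and $\int1=0$ determines the third:

$$\int\alpha=\frac1{u^2}\Big(\frac{\alpha|_{q_1}}6-\frac{\alpha|_{q_2}}5+\frac{\alpha|_{q_3}}{30}\Big).$$

The vertical tangent bundles of $Q$ and $\mathcal W$ agree on $\mathcal W|_{B_1}\cup(B_2\times W_0)$, whose inclusion in $\mathcal W$ is a homology equivalence. So the weights give the restrictions of $e$ and $p_1$ to $q_1,q_2$. The identities $\int e=\chi(M)=3$ and $\int p_1=3\,\mathrm{sign}(M)=3$ give their restrictions to $q_3$. The result is

$$e=(6,-5,30)\,u^2,\qquad p_1=(13,26,181)\,u^2 .$$

Consequently

$$\langle e^2,[Q]\rangle=6-5+30=31,\qquad \langle p_1^2,[Q]\rangle=\frac{169}6-\frac{676}5+\frac{32761}{30}=985 .$$

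The base is simply connected, so $\mathrm{sign}(Q)=\mathrm{sign}(M)\,\mathrm{sign}(\mathbb{CP}^2)$. By the signature theorem, the vertical class $L_2=(7p_2-p_1^2)/45$ therefore vanishes on $[Q]$. ∎

**Lemma 3.2.** *Let $G$ be $\mathrm{STOP}_4$ or $\mathrm{SPL}_4$. If $p_2$ vanishes on $\pi_8BG$, then $p_2=e^2$ in $H^8(BG)$.*

*Proof.* The space $G/\mathrm{SO}_4$ is 2-connected with finite $\pi_3$ [FQ, Theorems 8.3C and 8.7A]. The map $(p_1,e):BG\to K(\mathbb Q^2,4)$ restricts to a rational equivalence on $B\mathrm{SO}_4$. Its fiber $F$ is therefore simply connected and rationally 4-connected.

By the rational Hurewicz theorem, $p_2-e^2$ vanishes on $F$. By the Serre spectral sequence, it is then a polynomial in $p_1$ and $e$. This polynomial vanishes on $B\mathrm{SO}_4$, so it is zero. ∎

Proposition 3.1 and Lemma 3.2 prove Theorem B.

## 4. Families of instantons

In Sections 4 and 5, let $k\ge2$ and $B=S^{4k-5}$. Let $\pi:E\to B$ be a smooth oriented $S^4$-bundle with a section and with vertical tangent bundle $T$. We assume given a smooth map $\phi:E\to S^4$ of degree one on the fibers, and an oriented isomorphism $\iota:T\cong\phi^*TS^4$.

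Choose fiber metrics $g_b$ that are round over some open subset of $B$ and otherwise generic. After a homotopy, $\iota$ is an isometry. By Freed–Uhlenbeck transversality [FU, Chapter 3], the $SU(2)$ instantons on the fibers of $E$ form a smooth manifold $\mathcal M$ of dimension $5+\dim B=4k$. It is oriented in Subsection 4.3.

There is a universal $SU(2)$-bundle $\mathbb E\to\mathcal M\times_BE$. Indeed, the coupled spin Dirac operator is real and has odd index, so the gauge transformation $-1$ acts by $-1$ on its determinant line. After tensoring with this line, the tautological bundle descends (compare [AMR]). Let $\mu\in H^4(\mathcal M)$ be the restriction of $c_2(\mathbb E)$ to the section.

### 4.1. A uniform estimate

For $x\in E_b$, choose a diffeomorphism $v:E_b\to\mathbb H\cup\infty$ that gives oriented normal coordinates near $x$. This can be done smoothly for $x$ in each of finitely many compact sets covering $E$. All estimates below are uniform over these choices. Let $\rho_x^2$ be a smooth family of functions on the fibers, equal to $|v|^2$ near $x$ and positive elsewhere.

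For small $\lambda>0$, identify $E_b$ with the unit round sphere $(S^4,g_0)$ by the coordinate $v/\lambda$, and put

$$g_{x,\lambda}=\Big(\frac{2\lambda}{\lambda^2+\rho_x^2}\Big)^2g_b .$$

Sobolev norms refer to $g_0$ and $A_0$. Let $h_x$ be the matrix of $\rho_x^{-4}g_b$ in the coordinate $y=1/v\in\mathbb R^4$. It is asymptotically Euclidean: $h_x-1=O(|y|^{-2})$ and $\partial h_x=O(|y|^{-3})$. In the coordinate $w=\lambda/v$, the matrix of $g_{x,\lambda}$ is

$$4(1+\lambda^2/\rho_x^2)^{-2}\,h_x(w/\lambda).\tag{4.1}$$

Thus the metrics $g_{x,\lambda}$ are uniformly equivalent to $g_0$ and bounded in $W^{1,4}$. The expansion of $g_b$ in normal coordinates gives, uniformly in $\lambda$,

$$\|g_{x,\lambda}-g_0\|_{L^\infty\cap W^{1,4}(\{|v|\le r\})}=O(r^2).\tag{4.2}$$

Call a change of the data *small* if the metric changes little in $L^\infty\cap W^{1,4}$ and the connection changes little in $L^4$. Since $W^{1,2}\subset L^4$, the operator $\mathcal D:W^{1,2}\to L^2$ then changes little in norm.

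**Lemma 4.1.** *There is a constant $C$ such that, for all $x$, all small $\lambda$, and all $a\in\Omega^1(S^-)$,*

$$\|a\|_{W^{1,2}}\le C\big(\|d^*_{A_0}a\|_2+\|d^+_{A_0}a\|_2\big).$$

*Here $d^+$ is taken for $g_{x,\lambda}$, and $d^*$ for either $g_{x,\lambda}$ or $g_0$.*

*Proof.* We first prove $\|\nabla a\|_2\le C(\|d^*a\|_2+\|d^+a\|_2)$ for compactly supported 1-forms on $\mathbb R^4$. Here $d^+$ is taken for $h_x$, and $d^*$ for $h_x$ or the flat metric.

The operator is elliptic, and near infinity it is a small change of the flat one. So the estimate holds if we add the $L^2$ norm of $a$ over a fixed ball. If it failed without this term, Rellich's theorem would give a nonzero $a\in L^4$ with $\nabla a\in L^2$ and $d^*a=d^+a=0$. Since $\int da\wedge d\bar a=0$, we get $da=0$. Thus $a=df$, where $f$ solves a uniformly elliptic equation in divergence form. As $df\in L^4$, the mean oscillation of $f$ on balls is bounded. The De Giorgi–Nash estimate on large balls makes $f$ constant, a contradiction. The constant is uniform in $x$ by compactness, and it is invariant under dilation.

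Now take a logarithmic cutoff $\beta$, equal to $0$ for $|w|\le\lambda^{2/3}$ and to $1$ for $|w|\geq\lambda^{1/3}$. Then $\|d\beta\|_4\to0$ as $\lambda\to0$. By (4.2), the estimate on the round sphere applies to $\beta a$. By (4.1), the estimate just proved applies to $(1-\beta)a$, in a radial gauge at $w=0$. Adding the two leaves an error $C\|d\beta\|_4\|a\|_4$, which can be absorbed. ∎

### 4.2. Concentrated instantons

For an $SU(2)$ or $SU(3)$ instanton on a fiber, put $\lambda(A)=c\,(\max|F_A|_{g_b})^{-1/2}$. The constant $c$ is chosen so that $A_0$ on flat $\mathbb R^4$ would have $\lambda=1$. By Uhlenbeck compactness, the gauge classes of instantons with $\lambda(A)\geq\lambda_0>0$ form a compact set.

**Lemma 4.2.** *There is $q>4$ with the following property. If $\lambda=\lambda(A)$ is small, then $|F_A|$ has a unique maximum $x=x(A)$, and it is nondegenerate. In the coordinates above, $A$ is gauge equivalent to $A_0+a$, where $d_{A_0}^*a=0$ for $g_0$, and $\|a\|_q\to0$ uniformly as $\lambda\to0$. For $SU(3)$, we add a trivial line bundle to $A_0$.*

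*Proof.* Take any sequence with $\lambda\to0$, and rescale about maximum points. The curvatures become bounded on $\mathbb R^4$. A subsequence therefore converges smoothly on compact sets, up to gauge, to a nonflat anti-self-dual connection. By removal of singularities, Subsection 2.2, and the normalization, the limit is $A_0$.

This limit carries all the energy, so there is no second maximum at unbounded rescaled distance. The first assertion follows, since the flat norm of $F_{A_0}$ has a unique maximum, which is nondegenerate.

It also follows that the energy in a small fixed ball about $w=0$ is eventually as small as we wish. On this ball choose Uhlenbeck's gauge for the flat metric, so that the connection form $\alpha$ satisfies $d^*\alpha=0$ and $\|\alpha\|_4$ is small. In terms of the flat metric, anti-self-duality reads $F^+=\nu F^-$, where $|\nu|\le\kappa<1$ uniformly.

On compactly supported forms, $d^+\sigma\mapsto d^-\sigma$ is a singular integral operator of $L^2$ norm one. By interpolation, its $L^p$ norm is less than $1/\kappa$ for some $2<p<4$. Hence

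$$\|\nabla\sigma\|_p\le C\big(\|d^*\sigma\|_p+\|d^+\sigma-\nu d^-\sigma\|_p\big).$$

Apply this to $\chi\alpha$, for a fixed cutoff $\chi$. The Hölder and Sobolev inequalities give

$$\|\nabla(\chi\alpha)\|_p\le C\|\alpha\|_4\|\nabla(\chi\alpha)\|_p+C'\|\alpha\|_4,$$

where $C$ is independent of the ball. Absorbing the first term, we conclude that the curvatures are bounded in $L^p(S^4)$.

By weak compactness [Weh, Theorem A], a subsequence converges weakly in $W^{1,p}$, up to gauge, and the limit is again $A_0$. The convergence is strong in $L^q$ for $4<q<4p/(4-p)$. The local slice theorem [Weh, Theorem F] puts connections that are $W^{1,p}$-bounded and $L^q$-close to $A_0$ in Coulomb gauge, at the cost of a constant factor in the $L^q$ distance. ∎

**Corollary 4.3.** *Suppose $\lambda(A)$ is small. If $A$ is an $SU(2)$ instanton, then $\mathcal D_A$ is invertible. If $A$ is an $SU(3)$ instanton, then it reduces to $SU(2)$.*

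*Proof.* The first claim follows from Lemmas 4.1 and 4.2, conformal invariance, and the vanishing of the index.

For the second, let $\psi\in\Omega^1(S^-)$ be the off-diagonal block of $a$. The gauge condition and anti-self-duality give $d^*_{A_0}\psi=0$ and $|d^+_{A_0}\psi|\le C|a||\psi|$. Lemma 4.1 forces $\psi=0$. The line bundle that splits off is anti-self-dual, hence flat. ∎

The operators $\mathcal D_A$ thus have a compactly supported index $N\in K_c(\mathcal M)$.

For a small regular value $\lambda$, the set $Y=\{A\in\mathcal M:\lambda(A)\geq\lambda\}$ is a compact manifold with boundary $Z$. The map $x:Z\to E$ is smooth. It is a diffeomorphism over the round fibers, so it has degree $\pm1$.

### 4.3. Relations from $SU(3)$

**Proposition 4.4.** *One has $\langle\mathrm{ch}_{2k}N,[\mathcal M]\rangle=0$. If $\tilde\mu\in H_c^4(\mathcal M)$ lifts $\mu$, then $\langle\tilde\mu^k,[\mathcal M]\rangle=0$.*

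*Proof.* We first show, for the compactly supported Chern classes, that

$$\langle\mu^i\,c_j(-N),[\mathcal M]\rangle=0\qquad(j\geq1,\ 2i+j=2k).\tag{4.3}$$

**The cobordism.** Consider the space of gauge classes of $SU(3)$ connections with $c_2=1$ on the fibers of $E$. Such a connection either has central stabilizer, or equals $A\oplus(\det A)^{-1}$ for an irreducible $U(2)$ connection $A$.

By the slice theorem, a neighborhood of the reducibles consists of pairs $(A,\psi)$ modulo $U(2)$ gauge transformations, where $\psi$ is a small off-diagonal 1-form with $d_A^*\psi=0$. Replace $\psi$ by $r\psi$, with $r\geq0$ and $\|\psi\|_2=1$. This produces a Hilbert manifold $\widehat{\mathcal B}$ with boundary $\{r=0\}$. Dividing the off-diagonal part of the curvature by $r$ turns the anti-self-duality equation into

$$F_A^++r^2(\psi\wedge\psi)^+=0,\qquad d_A^+\psi=0.\tag{4.4}$$

So the equation extends to a Fredholm section over $\widehat{\mathcal B}$.

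Its zero set is compact. Indeed, $\lambda$ is bounded below on it, by the two statements of Corollary 4.3. If a sequence of solutions approaches a reducible, the elliptic estimate for $\mathcal D_A\psi=0$ gives a convergent subsequence of the $\psi$.

Since $\pi_4SU(3)=0$, the gauge group is connected and $\widehat{\mathcal B}$ is simply connected. Hence the determinant line of the section is orientable. Along the boundary, the directions of $\psi$ modulo phase are complex, so this also orients $\mathcal M$.

Perturb the section near its zero set by finitely many smooth forms, cut off in local slices. The solutions remain smooth, so the local trivializations of $E$ used to define Sobolev completions play no role. For a small generic perturbation, the zero set is a compact oriented $(4k-1)$-manifold with boundary in $\partial\widehat{\mathcal B}$. Therefore every cohomology class on $\widehat{\mathcal B}$ vanishes on the homological Euler class of the section restricted to $\partial\widehat{\mathcal B}$.

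**Its boundary.** For $r=0$, the first equation of (4.4) cuts out $\mathcal M$ transversally. Choose a compactly supported family of maps $\mathbb C^l\to\Omega^+(\mathbb E)$ over $\mathcal M$ that covers the cokernels of $\mathcal D_A$. The kernels of the stabilized operators form a rank $l$ bundle $\mathcal K$. The projection $\mathcal K\to\mathbb C^l$ is invertible off a compact set and represents $N$.

The second equation now reduces to the vanishing of the induced section of $\mathcal O(1)^l$ over $\mathbb P(\mathcal K)$. Put $s=c_1(\mathcal O(1))$. The Euler class of this section is a compactly supported lift of $s^l$. Apply the Segre class formula over $\mathcal M$ with its end collapsed to a point. It shows that the product of this class with $s^{j-1}$ pushes forward to $c_j(-N)$. So the left side of (4.3) is the value of $\mu^is^{j-1}$ on the boundary class.

It remains to extend $\mu$ and $s$ over $\widehat{\mathcal B}$. The universal $PU(3)$-bundle on $\widehat{\mathcal B}\times_BE$ has rational classes $c_2,c_3$. Over $\mathbb P(\mathcal K)$ it is the projectivization of $\mathbb E\oplus\mathcal O(-1)$. With $t=s/3$, normalizing the Chern roots to have sum zero gives

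$$c_2=c_2(\mathbb E)-3t^2,\qquad c_3=-2t\,\big(c_2(\mathbb E)+t^2\big).$$

The fiber integral of $c_3$ is $-2t$, and the restriction of $c_2$ to the section is $\mu-3t^2$. So $s$ and $\mu$ extend, and (4.3) follows.

**Conclusion.** In ordinary cohomology, $c_2(\mathbb E)=\mu+\phi^*\omega$ and $I=-2-\phi^*\omega$. Also $\mathrm{ch}\,\mathbb E=f(c_2(\mathbb E))$ for $f(c)=2\cos\sqrt c$. The family index theorem gives

$$\mathrm{ch}\,N=-2f'(\mu)-f(\mu)=\tfrac23\mu+\cdots\quad\text{in }H^*(\mathcal M).$$

Thus the Chern classes of $-N$ map to polynomials in $\mu$, and $c_2(-N)$ maps to $\frac23\mu$.

In a product of compactly supported classes, all factors but one may be replaced by their images in ordinary cohomology. Hence $\mathrm{ch}_{2k}N$ is a linear combination of the classes in (4.3), and $\tilde\mu^k=\frac32\mu^{k-1}c_2(-N)$. ∎

## 5. Eta forms

### 5.1. Secondary indices and the signature defect

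A *geometric family* $\mathcal F$ is a bundle $X\to Z$ of closed oriented 4-manifolds, with a fiber metric, a horizontal distribution, and a Hermitian bundle $P\to X$ with unitary connection. These data determine a connection $\nabla^T$ on the vertical tangent bundle, and a Bismut superconnection $\mathbb B_t$ for the operators $\mathcal D$.

If $\ker\mathcal D$ has constant rank, the transgression of the Chern form of $\mathbb B_t$ over $0<t<\infty$ is the *eta form* $\hat\eta(\mathcal F)$. It satisfies

$$d\hat\eta=\int_{X/Z}I(\nabla^T)\,\mathrm{ch}(P)-\mathrm{ch}(\ker\mathcal D-\mathrm{coker}\,\mathcal D),$$

see [BC] and [BGV, Theorem 10.32]. It commutes with pullback. Tensoring $P$ with a bundle from the base multiplies it by the Chern character form of that bundle.

Let $\nabla$ be another connection on the vertical tangent bundle, preserving some metric. Let $\tilde I$ be the Chern–Simons form with $d\tilde I=I(\nabla)-I(\nabla^T)$. For $Z$ closed, oriented and of odd dimension, put

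$$\eta(\mathcal F,\nabla)=\int_Z\hat\eta(\mathcal F)+\int_X\tilde I\wedge\mathrm{ch}(P).$$

Suppose that the data extend to $X'\to Y$, where $Y$ is compact and oriented with boundary $Z$. If the kernel has constant rank over $Y$, Stokes' theorem gives

$$\eta(\mathcal F,\nabla)=\int_{X'}I(\nabla)\,\mathrm{ch}(P)-\int_Y\mathrm{ch}(\ker\mathcal D-\mathrm{coker}\,\mathcal D).\tag{5.1}$$

If instead $\mathcal D$ is invertible over $Z$, then

$$\eta(\mathcal F,\nabla)=\int_{X'}I(\nabla)\,\mathrm{ch}(P)-\langle\mathrm{ch}\,\mathrm{Ind}\,\mathcal D,[Y,Z]\rangle.\tag{5.2}$$

To see this, make $\mathcal D$ surjective by a finite rank stabilization that vanishes near $Z$, as in [BGV, §9.5]. The eta form near $Z$ is unchanged, and Stokes' theorem applies again.

From now on, $\nabla$ is the connection on $T\to E$ pulled back by $\iota$ from the round sphere. Let $\mathcal E$ be the family $E\to B$ with trivial coefficients, and let $\bar{\mathcal E}$ be the same family with the opposite fiber orientation. By (5.1), $\eta(\mathcal E,\nabla)$ and $\eta(\bar{\mathcal E},\nabla)$ do not depend on the metric or the horizontal distribution.

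The isomorphism $TE\cong\pi^*TB\oplus\phi^*TS^4$ gives $E$ a stable framing. So $E$ bounds a compact oriented smooth manifold $R$. Using the framing to define the relative class, put

$$\mathrm{def}(E)=\langle L_k(R,E),[R,E]\rangle-\mathrm{sign}(R).$$

**Lemma 5.1.** $\mathrm{def}(E)=4^{k-1}\big(\eta(\bar{\mathcal E},\nabla)-\eta(\mathcal E,\nabla)\big)$.

*Proof.* The fiberwise signature operator is the graded difference of the operators $\mathcal D$ for the two orientations. Its index density is $\mathcal L$, and its eta form is $\hat\eta_{\rm sign}=\hat\eta(\bar{\mathcal E})-\hat\eta(\mathcal E)$.

Give the fibers constant volume and give $B$ the round metric. Dai's theorem [Da, Theorem 0.3] expresses the adiabatic limit of the signature eta invariant of $E$ as a sum of three terms.

- The first is the integral of the eta form against the $L$-form of $B$. That form is $1$, so in our normalization this term is $4^{k-1}\int_B\hat\eta_{\rm sign}$.
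- The second is the eta invariant of $B$ with coefficients in the fiber cohomology. It vanishes, since $H^0\oplus H^4$ is a trivial hyperbolic bundle.
- The third is a signature defined by the differentials of the Leray spectral sequence. It vanishes, since the sequence degenerates.

In the adiabatic limit, the Chern–Simons form between the Levi-Civita connection of $E$ and $\nabla^B\oplus\nabla^T$ tends to zero [BC]. The signature theorem of [APS] now gives

$$\int_RL_k-\mathrm{sign}(R)=4^{k-1}\int_B\hat\eta_{\rm sign}$$

for any connection on $TR$ extending $\nabla^B\oplus\nabla^T$. Replacing $\nabla^T$ by $\nabla$ adds exactly the Chern–Simons terms in the definition of $\eta$.

Finally, pass from $\nabla^B\oplus\nabla$ to the flat connection of the stable framing. The Chern–Simons form is a sum of a form from $B$ and a form from $S^4$, since both round spheres have $L$-form $1$. It has no component of degree $4k-1$. ∎

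### 5.2. A model for the end of the moduli space

Regard the first projection $S^4\times S^4\to S^4$ as the fiberwise one-point compactification of $TS^4$, with the diagonal as zero section. Give it round fibers and the horizontal distribution induced by the Levi-Civita connection.

Cut off $A_0$ in the radial gauge at $\infty$. This gives a $\mathrm{Spin}(4)$-invariant connection $A_1$ that is flat on $\{|w|\le\epsilon\}$, with $|A_1-A_0|=O(\epsilon)$. The fiber of the instanton bundle at $\infty$ is the representation $S^+$. We obtain two geometric families over $S^4$, which agree on $\{|w|\le\epsilon\}$:

- $\mathcal S_1$, whose coefficients are the instanton bundle with connection $A_1$;
- $\mathcal S_0$, whose coefficients are pulled back from the bundle $S^+$ on the base.

Fix a small $r$, and let $\lambda\ll r\epsilon$. Define the collapse map over $\phi$,

$$\Theta=(\phi\circ \mathrm{pr}_1,\phi'):E\times_BE\to S^4\times S^4 .$$

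It sends $(x,\exp_xv)$ to $\iota(v)/\lambda$ for $|v|\le r$, runs radially to $\infty$ for $r\le|v|\le2r$, and equals $\infty$ elsewhere.

Give $\mathrm{pr}_1:E\times_BE\to E$ the fiber metric $\chi g_0+(1-\chi)g_{x,\lambda}$, where $\chi=\chi(|v|/r)$ is $1$ for $|v|\le r$ and $0$ for $|v|\geq2r$. Choose a horizontal distribution that is pulled back by $\Theta$ on $\{|v|\le r\}$. Pulling back the coefficients of $\mathcal S_i$ by $\Theta$ defines geometric families $\mathcal F_i$ over $E$.

For small $r$ and $\epsilon$, Lemma 4.1 and (4.2) show that the operators of $\mathcal F_1$ are invertible, and that

$$\|a\|_4\le C\|\mathcal Da\|_2\quad\text{uniformly in }\lambda.\tag{5.3}$$

**Lemma 5.2.** *For small $r,\epsilon$ and sufficiently small $\lambda$, the family of instantons over $Z\subset\mathcal M$ is homotopic, through invertible families, to $x^*\mathcal F_1$ tensored with a flat real line bundle on $Z$.*

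*Proof.* First change $g_b$ conformally to $g_{x,\lambda}$, which preserves invertibility. Locally on $Z$, Lemma 4.2 gives $SU(2)$-isomorphisms $u$ from the model bundle to $\mathbb E$ whose fiberwise covariant derivatives are small in $L^q$. Since $A_0$ is irreducible and $W^{1,q}\subset C^0$, any two of them are uniformly close up to sign.

These signs define a flat real line bundle. After twisting by it, we average the local isomorphisms with a partition of unity, as quaternionic linear maps, and normalize. The fiberwise derivative of the resulting global isomorphism is still small in $L^q$. The linear homotopies of the metric and the connection then consist of small changes of $(g_{x,\lambda},A_0)$. They stay invertible by Lemma 4.1. ∎

**Lemma 5.3.** *For sufficiently small $\lambda$, one has $\int_E\hat\eta(\mathcal F_1)=\int_E\hat\eta(\mathcal F_0)$.*

*Proof.* The eta forms of $\phi^*\mathcal S_i$ come from $S^4$, so they integrate to zero over $E$. It therefore suffices to compare

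$$\mathcal G=\mathcal F_1\sqcup\phi^*\mathcal S_0\quad\text{and}\quad\mathcal G'=\phi^*\mathcal S_1\sqcup\mathcal F_0 .$$

Each contains two identical copies of the annulus $\{\lambda/\epsilon\le|v|\le r\}$. They have the same two inner pieces and the same two outer pieces, matched in opposite ways.

Let $J$ be the rotation by $\pi/2$ acting on pairs of sections over the annulus. Let $\theta(|v|)$ increase logarithmically from $0$ to $\pi/2$ inside the annulus, so that $\|d\theta\|_4\to0$ as $\lambda\to0$. Then $e^{\theta J}$ extends to a unitary isomorphism between the spaces of sections of $\mathcal G$ and $\mathcal G'$. Put

$$\mathbb B_{t,s}=\mathbb B_t(\mathcal G)+s\sqrt t\,c(d\theta)J,\qquad0\le s\le1,$$

where $c$ is Clifford multiplication. The function $\theta$ is constant in horizontal directions, so this isomorphism takes $\mathbb B_{t,1}$ to $\mathbb B_t(\mathcal G')$.

On each of the three regions, $\mathbb B_{t,s}$ is unitarily equivalent to a sum of two Bismut superconnections. So its heat kernel can be constructed from local parametrices, and the large time analysis of [BGV, Chapter 9] applies to it.

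Let $\mathcal D_s$ be the underlying operator. Define $\zeta:\phi^*S^+\to\Omega^0$ by multiplying with a nonnegative bump function near $v=0$ in $\phi^*\mathcal S_0$. Then $\mathcal D_0\oplus\zeta$ is invertible. By (5.3) and the smallness of $\|d\theta\|_4$, so is $\mathcal D_s\oplus\zeta$ for all $s$. Hence $\mathcal D_s$ is injective, and $\zeta$ identifies its cokernel with $\phi^*S^+$.

At $s=0$ and $s=1$, the cokernel consists of the constant sections in $\phi^*\mathcal S_0$ and $\mathcal F_0$ respectively. After a positive rescaling, the identification therefore preserves the connections at both ends. Consequently

$$\int_{E\times[0,1]}\mathrm{ch}(\mathrm{coker}\,\mathcal D_s)=0.\tag{5.4}$$

Apply Stokes' theorem to the closed Chern form of $\mathbb B_{t,s}+ds\,\partial_s+dt\,\partial_t$ on $E\times[0,1]\times[t_0,t_1]$, and let $t_0\to0$ and $t_1\to\infty$. The faces $s=0,1$ give the two eta integrals. The face $t=t_1$ tends to (5.4), up to sign. Up to a constant, the face $t=t_0$ contributes

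$$\int_0^1\!\!\int_E\mathrm{Str}\big(\sqrt{t_0}\,c(d\theta)J\,e^{-\mathbb B_{t_0,s}^2}\big)\,ds .$$

Near the support of $d\theta$, the superconnection is the conjugate by $e^{s\theta J}$ of two identical copies of one operator. So the diagonal of its heat kernel there has the form $k_t\otimes\mathrm{id}_{\mathbb R^2}+O(t^\infty)$. Since $\mathrm{tr}\,J=0$, this contribution tends to zero. ∎

## 6. Proof of Theorem C

Let $\xi=\bar\gamma(\alpha)$. One-point compactification, with $0$ as basepoint, sends $\xi$ to an element of $\pi_{4k-1}(\Omega^4S^4)=\pi_{4k+3}S^4$. This group is finite for $k\geq2$. Replacing $\alpha$ by a nonzero multiple, we assume that this element is zero.

### 6.1. The sphere bundle

Clutching by $\alpha$ gives a smooth $D^4$-bundle over $B$ with a vertical framing. Both are standard near the boundary and over the basepoint. The Alexander trick trivializes the bundle topologically. In the given framing, the derivative of this trivialization represents $\pm\xi$.

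Glue on a product disc to obtain an $S^4$-bundle $E\to B$ with a section. The trivialization gives a homeomorphism $(\pi,\phi):E\to B\times S^4$, and the framing gives $\iota:T\cong\phi^*TS^4$. The topological derivative of $\phi$ and the map $\iota$ differ by $\pm\xi$ on the top cell of $E$, and agree elsewhere. This has two consequences.

First, apply the signature theorem to the closed topological manifold $R\cup_E-(B\times D^5)$. Its signature is $\mathrm{sign}(R)$, and the stable framings of $E$ from the two sides differ by $\pm\xi$. Hence

$$\mathrm{def}(E)=\pm L_k(\xi),\tag{6.1}$$

and $L_k(\xi)$ is a nonzero constant times $p_k(\xi)$.

Second,

$$\phi'\simeq\phi\circ\mathrm{pr}_2:E\times_BE\to S^4\quad\text{relative to the diagonal}.\tag{6.2}$$

Indeed, these are the collapse maps of two fiberwise open embeddings $\phi^*TS^4\to E\times_BE$. One is given by $\iota$ and the exponential map, and the other by the trivialization. After shrinking the first into the second, they differ by a family of origin-preserving self-embeddings of $\mathbb R^4$. The space of these is equivalent to $\mathrm{TOP}_4$ by Kister's theorem. Our family is homotopic to $\pm\xi$ supported on the top cell, so it becomes trivial after compactification.

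Now deform $(\phi,\iota)$ to a smooth bundle map. Statements (6.1) and (6.2) are unaffected, and Sections 4 and 5 apply.

By (6.2), the bundle map $\iota\circ\mathrm{pr}_2:\mathrm{pr}_2^*T\to TS^4$ is homotopic, relative to the diagonal, to a bundle map $\iota'$ over $\phi'$. On the diagonal, the vertical derivative of $\Theta$ is a positive multiple of $\iota$. After a further homotopy, $\iota'$ therefore equals that derivative on $\{|v|\le r\}$. Let $\nabla'$ be the pullback of the round connection by $\iota'$.

### 6.2. The boundary term

We claim that

$$\eta(\mathcal F_1,\nabla')=\eta(\mathcal F_0,\nabla')=\eta(\mathcal E,\nabla).\tag{6.3}$$

For the first equality, Lemma 5.3 takes care of the eta forms. The difference of the Chern–Simons integrands is supported in $\{|v|\le r\}$, where it is pulled back from $S^4\times S^4$. Its integral vanishes, because $\dim(E\times_BE)=4k+3>8$.

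For the second, deform $\mathcal F_0$ to $\pi^*\mathcal E\otimes\phi^*S^+$ by changing the metric and the horizontal distribution. At the same time, deform $\iota'$ to $\iota\circ\mathrm{pr}_2$. Throughout, the kernel is zero and the cokernel is $\phi^*S^+$. The two integrands in (5.1) are pulled back from $S^4\times S^4$ and $S^4$ respectively, so both integrals vanish for dimension reasons. At the end of the deformation, the tensor product rule gives

$$\eta(\mathcal E,\nabla)\cdot\int_{S^4}\mathrm{ch}_2(S^+)=\eta(\mathcal E,\nabla).$$

This proves (6.3).

### 6.3. The index formula

Let $Y\subset\mathcal M$ be as in Subsection 4.2, and put $X=Y\times_BE$. Insert in a collar of $Z=\partial Y$ both the homotopy of Lemma 5.2 and the homotopy from $\iota\circ\mathrm{pr}_2$ to $\iota'$.

We obtain a bundle map from the vertical tangent bundle of $X$ to $TS^4$, covering some $\Phi:X\to S^4$. Put $\Omega=\Phi^*\omega$. For the pulled back round connection, the form $I$ equals $-2-\Omega$. The flat line bundle does not affect Chern forms or eta forms, and $x:Z\to E$ has degree $\pm1$. So (5.2), (6.3) and Proposition 4.4 give

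$$\pm\eta(\mathcal E,\nabla)=\int_X(2+\Omega)\,f(c),\tag{6.4}$$

where $c$ is the second Chern form of $\mathbb E$ and $f(c)=2\cos\sqrt c$.

The coefficient bundle of $\mathcal S_1$ is the pullback of $S^-$ from the second factor of $S^4\times S^4$. On $\partial X$, the forms $c$ and $\Omega$ are therefore pulled back from cohomologous forms on $S^4\times S^4$. Choose a primitive of their difference there, pull it back, and extend it to a form $\beta$ on $X$.

Replacing $c$ by $c-d\beta$ does not change the right side of (6.4). The change is the integral of a form from $S^4\times S^4$ over the $(4k+3)$-dimensional manifold $\partial X$.

Now $c-d\beta-\Omega$ defines a class in $H^4(X,\partial X)$ with zero fiber integral. It is thus pulled back from a class $\tilde\mu\in H^4(Y,Z)$. Restriction to the section shows that $\tilde\mu$ lifts $\mu$. Since $\Omega^2=0$ and $\tilde\mu^{k+1}=0$, the right side of (6.4) is a multiple of $\langle\tilde\mu^k,[Y,Z]\rangle$. This vanishes by Proposition 4.4.

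We have proved that $\eta(\mathcal E,\nabla)=0$. Composing $\phi$ and $\iota$ with a reflection of $S^4$ preserves (6.2) and $\nabla$, so the same proof gives $\eta(\bar{\mathcal E},\nabla)=0$. By Lemma 5.1 and (6.1), $p_k(\xi)=0$. ∎

## 7. Proof of Theorem A and Corollary 1.1

The case $n\ne4$ is [ST, Theorem B]. From now on, $n=4$.

### 7.1. The cases $m=2,3,4$

Take $\xi$ from Theorem B. We show that no nonzero multiple of $j_m(\xi)\in\pi_{6-m}\mathrm t\overline{\mathrm{Emb}}_m$ lies in the image of $\bar\gamma$. For $m=4$, this is Theorem C with $k=2$.

For $m=2,3$, let $C_m$ be the closed complement of $H_m$ in $D^4$. Isotopy extension gives a fiber sequence

$$\overline{\mathrm{Diff}}_\partial(C_m)\to\overline{\mathrm{Diff}}_\partial(D^4)\to\overline{\mathrm{Emb}}_m,$$

where the bars again denote null-homotopies of the derivative. There is also a map $\overline{\mathrm{Diff}}_\partial(C_m)\to\overline{\mathrm{Emb}}_{m+1}$, defined as follows.

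- The manifold $C_3$ is a union of two discs. We restrict to one of them.
- The manifold $C_2$ is $S^1\times D^3$. As in [BG], we lift to the cover $\mathbb R\times D^3$ and restrict to $[-1,1]\times D^3$. A compact family of such embeddings lands in a long finite cylinder, which is a disc.

Composing with the connecting homomorphism gives

$$r_m:\pi_{6-m}\overline{\mathrm{Emb}}_m\to\pi_{5-m}\overline{\mathrm{Emb}}_{m+1}.$$

The same construction in the topological category gives $r_m^t$, and $r^t_m\bar\gamma=\bar\gamma r_m$.

On the fibers over the standard embeddings, the connecting homomorphism is induced by the Puppe map $C_m/\partial C_m\to S^{m+1}$ of the cofibration

$$H_m/(H_m\cap\partial D^4)\to D^4/\partial D^4\to C_m/\partial C_m .$$

This map has degree $\pm1$ on the $(m+1)$-disc to which we restrict. Hence $r^t_mj_m=\pm j_{m+1}$. The claim for $m=3$, and then for $m=2$, follows from the claim for $m=4$.

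Finally, $\pi_6$ and $\pi_7$ of $\mathrm O_4$ and of $\mathrm V_{4,m}$ are finite. By (2.1), the three comparison maps agree on $\pi_{6-m}\otimes\mathbb Q$, so none of them is surjective there.

### 7.2. The case $m=1$

Put $\mathrm V^{pl}_{4,1}=\mathrm{PL}_4/\mathrm{PL}_{4,1}$. By [ST, Theorem 2.3 and §12], $\bar\gamma$ factors as

$$\overline{\mathrm{Emb}}_\partial(D^1,D^4)\simeq\Omega^2\mathrm V^{pl}_{4,1}\to\Omega^2\mathrm V^t_{4,1}.$$

Kurata proved in 1976 that $\mathrm V^{pl}_{4,1}\to\mathrm V^t_{4,1}$ is an equivalence. We take this statement, his Theorem 1(2), from [CK, §3], and use it only here. So $\bar\gamma$ is an equivalence.

The sequences (2.1) consist of grouplike spaces. Their projections are onto on $\pi_0$, because $\pi_1\mathrm V_{4,1}=0$ and $\pi_1\mathrm O_3\to\pi_1\mathrm O_4$ is onto. The five lemma shows that $\gamma$ and $\gamma^{fr}$ are equivalences too. This completes the proof of Theorem A. ∎

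### 7.3. Proof of Corollary 1.1

By [ST, Theorem A(c) and §9.2], $\bar\gamma$ factors as $\overline{\mathrm{Diff}}_\partial(D^4)\simeq\Omega^5\mathrm{PL}_4\to\Omega^5\mathrm{TOP}_4$. So Theorem C gives the first assertion, and Lemma 3.2 gives the second. No nonzero multiple of the class $\xi$ of Theorem B comes from $\pi_7\mathrm{PL}_4$. Its image in $\pi_7(\mathrm{TOP}_4/\mathrm{PL}_4)$ therefore has infinite order. ∎

## References

[AMR] S. Akbulut, T. Mrowka, Y. Ruan. Torsion classes and a universal constraint on Donaldson invariants for odd manifolds. *Trans. Amer. Math. Soc.* 347 (1995).

[AHS] M. Atiyah, N. Hitchin, I. Singer. Self-duality in four-dimensional Riemannian geometry. *Proc. Roy. Soc. London A* 362 (1978).

[APS] M. Atiyah, V. Patodi, I. Singer. Spectral asymmetry and Riemannian geometry I. *Math. Proc. Cambridge Philos. Soc.* 77 (1975).

[Ba] D. Baraglia. Constraints on families of smooth 4-manifolds from Bauer–Furuta invariants. arXiv:1907.03949.

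[BGV] N. Berline, E. Getzler, M. Vergne. *Heat kernels and Dirac operators.* Springer, 1992.

[BC] J.-M. Bismut, J. Cheeger. η-invariants and their adiabatic limits. *J. Amer. Math. Soc.* 2 (1989).

[Bo] S. Boyer. Simply-connected 4-manifolds with a given boundary. *Trans. Amer. Math. Soc.* 298 (1986).

[BG] R. Budney, D. Gabai. Knotted 3-balls in $S^4$. arXiv:1912.09029.

[Bu] U. Bunke. On the gluing problem for the η-invariant. *J. Differential Geom.* 41 (1995).

[BL] D. Burghelea, R. Lashof. The homotopy type of the space of diffeomorphisms I, II. *Trans. Amer. Math. Soc.* 196 (1974).

[CK] J. C. Cha, B. Kim. Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual. arXiv:2609.28598.

[Da] X. Dai. Adiabatic limits, nonmultiplicativity of signature, and Leray spectral sequence. *J. Amer. Math. Soc.* 4 (1991).

[DS] S. Donaldson, D. Sullivan. Quasiconformal 4-manifolds. *Acta Math.* 163 (1989).

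[FU] D. Freed, K. Uhlenbeck. *Instantons and four-manifolds.* Springer, 1984.

[Fr] M. Freedman. The topology of four-dimensional manifolds. *J. Differential Geom.* 17 (1982).

[FQ] M. Freedman, F. Quinn. *Topology of 4-manifolds.* Princeton University Press, 1990.

[GR] S. Galatius, O. Randal-Williams. Algebraic independence of topological Pontryagin classes. arXiv:2208.11507.

[KPT] S. Kang, J. Park, M. Taniguchi. Exotic diffeomorphisms and psc metrics on the 4-sphere. arXiv:2611.37808.

[KS] R. Kirby, L. Siebenmann. *Foundational essays on topological manifolds, smoothings, and triangulations.* Princeton University Press, 1977.

[Ko] H. Konno. Diffeomorphism groups and gauge theory for families. arXiv:2604.15087.

[KK] M. Krannich, A. Kupers. Pontryagin–Weiss classes and a rational decomposition of spaces of homeomorphisms. arXiv:2504.20265.

[KM] P. Kronheimer, T. Mrowka. *Monopoles and three-manifolds.* Cambridge University Press, 2007.

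[LX] J. Lin, Y. Xie. Configuration space integrals and formal smooth structures. arXiv:2310.14156.

[OP] P. Orson, M. Powell. Mapping class groups of simply connected 4-manifolds with boundary. arXiv:2207.05986.

[ST] P. Salvatore, V. Turchin. On the smoothing theory delooping of disc diffeomorphism and embedding spaces. arXiv:2407.14699.

[Weh] K. Wehrheim. *Uhlenbeck compactness.* European Mathematical Society, 2004.

[Wei] M. Weiss. Rational Pontryagin classes of Euclidean fiber bundles. *Geom. Topol.* 25 (2021).
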